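\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\title[A syzygy theorem for Hecke algebras]
{A syzygy theorem for Hecke algebras of totally disconnected groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\COP}{\mathcal{C}\mathrm{op}}
\newcommand{\FP}{\mathrm{FP}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\cl}{cl}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
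\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\begin{document}

\begin{abstract}
We prove a syzygy theorem for the Hecke algebra of an arbitrary totally
disconnected group. A smooth representation over a field of characteristic zero
has finite projective dimension if the differentials of one projective
resolution are supported in a fixed compact set, and the dimension is bounded by
a polynomial in the size of this set. For torsionfree discrete groups the
theorem holds over the integers. We deduce that Bernstein's theorem on the global
dimension extends to all groups acting properly, smoothly and cocompactly on a
complex with finite-dimensional rational homology, and that Talelli's conjecture
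on periodic cohomology is true for groups of type $\FP_\infty$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

\subsection{The $\COP$-Farrell-Jones Conjecture and finite resolutions}

By a \emph{td-group} we mean a totally disconnected Hausdorff group which is
locally compact and second countable. If $R$ is a ring containing $\IQ$, the
non-degenerate modules over the Hecke algebra $\calh(G;R)$ are the same as the
smooth $R[G]$-modules. For Noetherian $R$ of finite global dimension, the
$\COP$-Farrell-Jones Conjecture of Bartels and L\"uck~\cite[Conjecture~1.1]{BL1}
describes $K_*(\calh(G;R))$ in terms of the compact open subgroups $U$ of $G$.
It predicts in particular that
\begin{equation}\label{eq:K0}
  \bigoplus_{U} K_0(\calh(U;R)) \to K_0(\calh(G;R))
\end{equation}
is onto. It has been proved for reductive $p$-adic groups~\cite{BL2} and for
completed Kac-Moody groups~\cite{BLW}.

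Its application to representation theory in~\cite{BL2} is that every finitely
generated smooth complex representation of a reductive $p$-adic group has a
finite resolution by sums of compactly induced representations. This statement
has two independent halves. One is the surjectivity of~\eqref{eq:K0}. The other
is Bernstein's theorem~\cite{Bernstein} that the representation has a finite
projective resolution, which is what gives it a class in $K_0$ in the first
place. The finite length comes from the dimension of the Bruhat-Tits building,
see~\cite{Vigneras,CW}. It fails for general td-groups, even in the presence of
a resolution by finitely generated projective modules. An example is the trivial
representation of Thompson's group $F$, see~\cite{BG}.

In this paper we find the condition under which the second half holds for
\emph{all} td-groups. It involves only the supports of morphisms, the structure
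on which~\cite{BL1} is built. We do not prove the first half, and we do not prove
the $\COP$-Farrell-Jones Conjecture.

\subsection{The main theorem about supports and projective dimension}

We treat two situations at the same time.

\begin{convention}\label{con:setting}
Throughout, $G$ and $k$ are as in one of the following cases.
\begin{enumerate}
\item\label{case:td} $G$ is a td-group and $k = \IQ$;
\item\label{case:discrete} $G$ is a countable discrete group and
  $k \subseteq \IQ$ is a subring in which the orders of all finite subgroups of
  $G$ are invertible.
\end{enumerate}
We let $R$ be a unital, not necessarily commutative $k$-algebra. All
$R[G]$-modules are smooth. Projectivity, $\Ext$ and the projective dimension
$\pd$ refer to the category of smooth $R[G]$-modules, unless we write ``over $R$''.
\end{convention}

Thus $R$ can be any ring if $G$ is discrete and torsionfree. For a compact open
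subgroup $K$ and a smooth $R[K]$-module $W$, let
$\ind_K^G W = \bigoplus_{gK \in G/K} gW$ be the compactly induced module. A
$G$-map $d \colon \ind_K^G W \to \ind_K^G W'$ is \emph{supported in}
$S \subseteq G$ if $d(W) \subseteq \sum_{s \in S} sW'$. If $W$ is finitely
generated, every such map is supported in some compact set.

\begin{theorem}[Syzygy Theorem]\label{the:syzygy}
Let $K \subseteq G$ be a compact open subgroup and $D \ge 2$ an integer. Let
$S = S^{-1} = KSK$ be a union of at most $D$ cosets $gK$, one of which is $K$.
Consider an exact sequence of $R[G]$-modules
\[
  \cdots \xrightarrow{d_3} \ind_K^G W_2 \xrightarrow{d_2} \ind_K^G W_1
  \xrightarrow{d_1} \ind_K^G W_0 \to M \to 0,
\]
in which every $W_i$ is projective over $R$.
\begin{enumerate}
\item\label{the:syzygy:n} If $M$ is projective over $R$ and $d_1, \ldots, d_n$
  are supported in $S$ for some $n \ge (2D)^{16}$, then $\pd M < n$;
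\item\label{the:syzygy:all} If $M$ has finite projective dimension $l$ over $R$
  and all $d_i$ are supported in $S$, then $\pd M < l + (2D)^{16}$.
\end{enumerate}
\end{theorem}

The bound depends neither on $G$ nor on the ranks of the $W_i$, which may be
infinite. The Koszul complex of $\IZ^r$ has $D = 2r+1$ and length $r$, so any
bound has to grow at least linearly in $D$. The periodic resolution of $\IZ$ over
$\IZ[\IZ/2]$ shows that the condition on $k$ is needed.

The theorem characterizes the representations which define classes in $K_0$.

\begin{corollary}\label{cor:perfect}
Let $R$ have finite global dimension. An $R[G]$-module has a finite resolution by
finitely generated projective modules if and only if, for some compact open
subgroup $K$, it has a resolution by modules $R[G/K]^{r_i}$, $r_i < \infty$,
whose differentials are all supported in one compact set.
\end{corollary}

If~\eqref{eq:K0} is onto, the argument of~\cite{BL2} turns such a finite
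resolution into one by sums of compactly induced modules.

\subsection{Periodic resolutions}

\begin{theorem}\label{the:periodic}
Let $M$ be an $R[G]$-module of finite projective dimension over $R$. Suppose that
there is an exact sequence
\[
  0 \to M \to P_{q-1} \to \cdots \to P_0 \to M \to 0
\]
with $q \ge 1$ and all $P_i$ finitely generated projective. Then $M$ is projective.
\end{theorem}

A discrete group $G$ has \emph{periodic cohomology after some steps} if there is
$q \ge 1$ such that the functors $H^i(G;-)$ and $H^{i+q}(G;-)$ are naturally
equivalent for all large $i$. Such groups arise from free proper actions on
$\IR^a \times S^b$, see~\cite{AS}. Talelli has conjectured that a torsionfree
group of this kind has finite cohomological dimension. This is known for groups
in Kropholler's hierarchy, see~\cite{MT,Talelli}. To our knowledge the following
case was open.

\begin{corollary}\label{cor:Talelli}
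A torsionfree group of type $\FP_\infty$ with periodic cohomology after some
steps has finite cohomological dimension.
\end{corollary}

\subsection{Actions on complexes with finitely generated homology}

In Bernstein's theorem one can replace the contractible building by any complex
whose homology is finitely generated.

\begin{theorem}\label{the:actions}
Let $Z$ be a non-empty $G$-$CW$-complex with finitely many equivariant cells and
compact open isotropy groups. Suppose that $H_*(Z;k)$ is finitely generated over
$k$. Then the trivial module $k$ has a finite resolution by finitely generated
projective $k[G]$-modules. If $R$ has finite global dimension, then so has the
category of smooth $R[G]$-modules.
\end{theorem}

\begin{corollary}\label{cor:complexes}
Let $B$ be a connected finite $CW$-complex with fundamental group $\pi$ and
universal covering $\widetilde B$.
\begin{enumerate}
\item If $H_*(\widetilde B;\IQ)$ is finite-dimensional, then $\pi$ has finite
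  cohomological dimension over $\IQ$;
\item\label{cor:complexes:Z} If $H_*(\widetilde B;\IZ)$ is finitely generated and
  $\pi$ is torsionfree, then $K(\pi,1)$ is finitely dominated;
\item If in~\ref{cor:complexes:Z} the complex $B$ is homotopy equivalent to a
  closed manifold, then $\pi$ is a Poincar\'e duality group.
\end{enumerate}
\end{corollary}

The earlier results in this direction that we know of assume that the group
belongs to a special class, for instance that it is solvable or lies in
Kropholler's hierarchy, see~\cite{MT,Petrosyan}.

\subsection{The method and its origins}

A resolution with bounded supports maps to the standard resolution of $G$ in such
a way that its $n$-th term lands on edge paths of length $n$ in a graph of
bounded degree. Theorem~\ref{the:vanishing} says that for large $n$ such paths
carry no cohomology. The reason is that only exponentially many of them start at
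a vertex, while each spans a simplex of volume at most $(C/\sqrt n)^n$.

The closest earlier work is OpenAI's proof of the Bass trace conjecture for
discrete groups~\cite{OpenAI}. As we recall it, that proof rests on the same
volume estimate and on a vanishing statement of this type with complex
coefficients, and we claim no credit for this idea. Cutting a complex repeatedly
along nearly minimal hypersurfaces goes back to Guth~\cite{Guth} and
Papasoglu~\cite{Papasoglu}. Auxiliary Cantor sets were used in this context by
Braun and Sauer~\cite{BS} and by Alpert~\cite{Alpert}. The functional ``area minus
a multiple of the volume'' in Lemma~\ref{lem:piece} is familiar from Gromov's
$\mu$-bubbles. We use no result from these papers. We construct the hypersurfaces
by a local rule from a coloring of the graph, so that they can be averaged
against any invariant finitely additive measure, including one with values in
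$\IZ$.

\tableofcontents

\section{Smooth modules and weighted chain complexes}\label{sec:modules}

\subsection{Projective smooth modules}

For a compact open subgroup $U$, taking $U$-invariants is exact on smooth
modules, since we can average. Hence $R[G/U]$ is projective. Every module is a
quotient of a sum of such modules. So projective modules are projective over $R$,
and a finitely generated projective module is a direct summand of some
$R[G/K]^r$ for every sufficiently small $K$.

\begin{lemma}\label{lem:projective}
Let $U \subseteq G$ be a compact open subgroup and $W$ a smooth $R[U]$-module
which is projective over $R$. Then $W$ is a projective $R[U]$-module and
$\ind_U^G W$ is a projective $R[G]$-module.
\end{lemma}

\begin{proof}
Choose open normal subgroups $U_1 \supseteq U_2 \supseteq \cdots$ of $U$ forming
a neighborhood basis of $1$. Let $e_i$ be the operator of averaging over $U_i$,
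and put $e_0 = 0$. Then $W$ is the direct sum of the modules
$W_i = (e_i - e_{i-1})W$. Each $W_i$ is projective over $R$, and
$w \mapsto [U:U_i]^{-1} \sum_{u \in U/U_i} u \otimes u^{-1}w$ exhibits it as a
direct summand of the projective module $R[U/U_i] \otimes_R W_i$, where $U$ acts
on the first factor. Finally, induction is left adjoint to the exact restriction
functor and so preserves projectives.
\end{proof}

\subsection{$G$-graphs and the standard resolution}

\begin{definition}\label{def:graph}
A \emph{$G$-graph of degree at most $D$}, for $D \ge 2$, is a non-empty $G$-set
$X$ with finitely many orbits and compact open isotropy groups, together with a
$G$-invariant graph structure in which each vertex has at most $D$ neighbors. Its
path metric is denoted by $\delta$ and may take the value $\infty$. The
\emph{length} of a tuple $(x_0, \ldots, x_j)$ of vertices is
$\sum_{i=1}^j \delta(x_{i-1},x_i)$.
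\end{definition}

Let $C_j(X)$ be the free $k$-module on $X^{j+1}$, with the differential
\[
  \partial(x_0, \ldots, x_j) = \sum_{i=0}^j (-1)^i
  (x_0, \ldots, \widehat{x_i}, \ldots, x_j).
\]
This is a projective resolution of the trivial $k[G]$-module $k$, and it splits
over $k$. If the $R[G]$-module $M$ is projective over $R$, then
$C_*(X) \otimes_k M$ with the diagonal action is a projective resolution of $M$
by Lemma~\ref{lem:projective}.

\subsection{Weighted chain complexes}

\begin{definition}\label{def:weighted}
Let $X$ be a $G$-graph and $\lambda \ge 1$ an integer. A \emph{weighted chain
complex of slope $\lambda$} is a chain complex $(F_*,d)$ of $R[G]$-modules in
non-negative degrees with decompositions of $R$-modules
\[
  F_j = \bigoplus_{x \in X} \; \bigoplus_{w = 0}^{\lambda j} F_j(x,w)
\]
such that $gF_j(x,w) = F_j(gx,w)$ for $g \in G$, and $d$ maps $F_j(x,w)$ to the
sum of those $F_{j-1}(y,w')$ for which $\delta(x,y) \le w - w'$.
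\end{definition}

An \emph{augmentation} is a $G$-map $\epsilon \colon F_0 \to M$ with
$\epsilon \circ d = 0$. We do not require exactness.

\begin{lemma}\label{lem:comparison}
Let $F_*$ be a weighted chain complex of slope $\lambda$ with an augmentation to
$M$. There is a $G$-chain map $f_* \colon F_* \to C_*(X) \otimes_k M$, compatible
with the augmentations, such that the image of $f_j$ involves only tuples of
length at most $\lambda j$.
\end{lemma}

\begin{proof}
Let $\pi_x$ be the projection of $F_j$ onto $\bigoplus_w F_j(x,w)$. Put
\[
  f_j(a) = \sum_{(x_0, \ldots, x_j)} (x_0, \ldots, x_j) \otimes
  \epsilon \, \pi_{x_j} \, d \, \pi_{x_{j-1}} \, d \cdots d \, \pi_{x_0}(a).
\]
The sum is finite, and $f_j$ is equivariant and $R$-linear. Now apply $\partial$
and use $\sum_x \pi_x = \id$. Omitting $x_0$ gives $f_{j-1}(da)$. Omitting $x_i$
for $0 < i < j$ gives zero since $dd = 0$, and omitting $x_j$ gives zero since
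$\epsilon d = 0$. So $f_*$ is a chain map, and it clearly respects the
augmentations. In a non-zero term each step from $x_{i-1}$ to $x_i$ lowers the
weight by at least $\delta(x_{i-1},x_i)$. Hence the length is at most $\lambda j$.
\end{proof}

\section{Invariant measures on spaces of colorings}\label{sec:colorings}

Let $X$ be a $G$-graph and $L$ a natural number. An \emph{$L$-coloring with $m$
colors} is a map $\omega \colon X \to \{1, \ldots, m\}$ with
$\omega(x) \ne \omega(y)$ whenever $0 < \delta(x,y) \le L$. These maps form a
compact totally disconnected $G$-space $\Omega$ in the product topology. An
\emph{invariant measure} on $\Omega$ is a finitely additive $G$-invariant function
$\mu$ from the clopen subsets of $\Omega$ to $k$ with $\mu(\Omega) = 1$. It may
take negative values.

\begin{lemma}\label{lem:measure}
For every $L$ there is $m$ such that $\Omega$ carries an invariant measure.
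\end{lemma}

\begin{proof}
Suppose that $k = \IQ$. Let $m$ bound the cardinalities of the balls of radius
$L$. Give the vertices independent uniform labels in $[0,1]$. The probability that
a given vertex starts a sequence of $t$ steps of size at most $L$ with decreasing
labels is at most $m^t/(t+1)!$. So almost surely the labels are distinct and there
is no infinite such sequence. We can then recursively give each vertex $x$ the
least color not used by a vertex of smaller label within distance $L$ of $x$. The
law of this coloring is a $G$-invariant probability measure on $\Omega$. Compose
it with a $\IQ$-linear map $\IR \to \IQ$ sending $1$ to $1$.

Now suppose that $G$ is discrete. Choose representatives $x_1, \ldots, x_r$ of the
orbits in $X$. The set $T$ of all $t \ne 1$ with $\delta(x_i,tx_i) \le L$ for some
$i$ is finite. For $t \in T$ and a coset $c = g\langle t \rangle$ we define a
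finite set $E_{t,c}$ with weights in $k$. Its elements are maps $\theta$ from $c$
to a cyclic group satisfying $\theta(ht) = \theta(h) + 1$ for $h \in c$.
\begin{itemize}
\item If $t$ has infinite order, take the three such maps to $\IZ/3$, each with
  weight $1$, and the two such maps to $\IZ/2$, each with weight $-1$.
\item If $t$ has finite order $q$, take the $q$ such maps to $\IZ/q$, each with
  weight $1/q$.
\end{itemize}
In both cases the weights add up to $1$. Hence products of weights define a
finitely additive $k$-valued function of total mass $1$ on the clopen subsets of
$\Omega' = \prod_{t,c} E_{t,c}$. Left translation by $G$ permutes the factors and
preserves the weights, so this function is $G$-invariant.

A point of $\Omega'$ is a map $\omega'$ from $G$ to a fixed finite set, with one
coordinate for each $t \in T$, and $\omega'(gt) \ne \omega'(g)$ holds for all
$g \in G$ and $t \in T$. Give $x \in Gx_i$ the color
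$\bigl(i, \{\omega'(g) \mid gx_i = x\}\bigr)$. If $gx_i \ne g'x_i$ have distance
at most $L$, then $g^{-1}g' \in T$. So the two sets of values are disjoint, and we
obtain an $L$-coloring. This defines a continuous $G$-map $\Omega' \to \Omega$ for
suitable $m$, along which we push the measure forward.
\end{proof}

\section{Chains of linear length}\label{sec:vanishing}

Fix a $G$-graph $X$ of degree at most $D$, an integer $\lambda \ge 1$, and an
integer
\begin{equation}\label{eq:n}
  n \ge (2D)^{8\lambda + 8}.
\end{equation}
Put $\ell = \lambda n$. Let $Y$ be the semi-simplicial set whose $j$-simplices,
for $0 \le j \le n$, are the tuples $(x_0, \ldots, x_j)$ of length at most $\ell$.
By the triangle inequality they are closed under omitting entries. The chain
complex $C_*(Y)$ over $k$ is a subcomplex of $C_*(X)$ consisting of projective
$k[G]$-modules. This section is devoted to the following result.

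\begin{theorem}[Vanishing Theorem]\label{the:vanishing}
The inclusion $C_*(Y) \to C_*(X)$ is $G$-chain homotopic to a map which is zero in
degree $n$.
\end{theorem}

For each coloring we will cut the realization $|Y|$ into bounded pieces, then cut
the cuts, and so on. A volume estimate will show that nothing is left after $n$
steps.

\subsection{Distance functions and volumes}

The $CW$-complex $|Y|$ is locally finite. Every simplex is a face of an
$n$-simplex, as one sees by repeating a vertex. For $v \in X$ define a continuous
function $\varphi_v$ on $|Y|$, affine on each simplex, by
\[
  \varphi_v\Bigl(\sum_i t_i x_i\Bigr) = \sum_i t_i \, \delta(v,x_i).
\]
Put $B_v(s) = \{\varphi_v \le s\}$ and $\psi_v = (2D)^{-\varphi_v}$. On simplices
in other components of the graph we have $\varphi_v = \infty$ and $\psi_v = 0$,
and these simplices can be ignored in all estimates involving $v$.

On a simplex with first vertex $x_0$ we have
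$|\varphi_v - \delta(v,x_0)| \le \ell$. Hence the sets $B_v(\ell)$ cover $|Y|$. A
simplex meeting $B_v(s)$ has all its vertices within distance $s + \ell$ of $v$,
so $B_v(s)$ is compact. The triangle inequality, and the fact that a sphere of
radius $r$ in $X$ has at most $D^r$ points, give
\begin{equation}\label{eq:basic}
  \varphi_x + \varphi_v \ge \delta(x,v)
  \qquad \text{and} \qquad
  \sum_{v \in X} (2D)^{-\delta(x,v)} \le 2.
\end{equation}

Let $\sigma = (x_0, \ldots, x_n)$ be an $n$-simplex with characteristic map
$\chi_\sigma \colon \Delta^n \to |Y|$. Put
$r_i = \max\{1, \delta(x_{i-1},x_i)\}$. Give this copy of $\Delta^n$ the Euclidean
metric in the coordinates
\[
  z_i = \sqrt n \cdot r_i \cdot (t_i + \cdots + t_n), \qquad i = 1, \ldots, n.
\]
In these coordinates
\[
  \varphi_v \circ \chi_\sigma = \delta(v,x_0) + \sum_{i=1}^n
  \frac{\delta(v,x_i) - \delta(v,x_{i-1})}{\sqrt n \cdot r_i} \cdot z_i.
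\]
Every coefficient has absolute value at most $1/\sqrt n$. So
$\varphi_v \circ \chi_\sigma$ is $1$-Lipschitz. For a Borel set
$B \subseteq |Y|$, let $\vol_p(B)$ be the sum over all $n$-simplices $\sigma$ of
the $p$-dimensional Hausdorff measures of the sets $\chi_\sigma^{-1}(B)$. We do
not need the metrics to agree on common faces.

\begin{lemma}\label{lem:volume}
Put $V_0 = 2 \cdot (2D)^{2\ell + n} \cdot \bigl(e(\lambda+1)/\sqrt n\bigr)^n$ and
$V_j = (6D)^j V_0$. Then
\[
  \int_{|Y|} \psi_x \, d\vol_n \le V_0 \quad \text{for all } x \in X,
  \qquad \text{and} \qquad V_n < (2D)^{-\ell}.
\]
\end{lemma}

\begin{proof}
Since $\sum_i r_i \le (\lambda+1)n$ and $n! \ge (n/e)^n$, the volume of an
$n$-simplex is
\[
  \frac{n^{n/2} \cdot r_1 \cdots r_n}{n!} \le
  \Bigl(\frac{e(\lambda+1)}{\sqrt n}\Bigr)^n.
\]
An $n$-simplex with given first vertex $x_0$ can be encoded by an edge path with
at most $\ell$ edges together with $n$ markers. After padding, this is a word of
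length $\ell + n$ in $D + 2 \le 2D$ letters. So there are at most $(2D)^{\ell+n}$
such simplices. On each of them $\psi_x \le (2D)^{\ell - \delta(x,x_0)}$. Summing
over $x_0$ and using~\eqref{eq:basic} proves the first claim. For the second we
use $\sqrt n \ge (2D)^{4\lambda+4}$ and $2D \ge 4$ to get
\[
  (2D)^\ell \cdot V_n
  = 2 \Bigl(\frac{3e(\lambda+1)(2D)^{3\lambda+2}}{\sqrt n}\Bigr)^n
  \le 2 \Bigl(\frac{3e(\lambda+1)}{4^{\lambda+2}}\Bigr)^n < 2 \cdot 2^{-n} \le 1.
  \qedhere
\]
\end{proof}

A \emph{polyhedron of dimension $\le p$} is a subset $B \subseteq |Y|$ such that
each $\chi_\sigma^{-1}(B)$ is a finite union of compact convex polytopes of
dimension $\le p$. It is closed in $|Y|$. Locally finite unions of polyhedra, and
their intersections with the sets $\{\varphi_x \le s\}$ and $\{\varphi_x \ge s\}$,
are again polyhedra.

If $A \subseteq W$ are polyhedra of dimension $\le p$, then so is the closure
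$\cl(W \setminus A)$, and the frontier
\[
  \partial_W A = A \cap \cl(W \setminus A)
\]
is a polyhedron of dimension $\le p-1$. Indeed, in each simplex $W \setminus A$ is
described by finitely many affine equations and inequalities, so taking the
closure adds only a set of smaller dimension. Moreover each simplex meets only
finitely many others, and the gluing maps are affine.

Since $\varphi_x$ is affine and $1$-Lipschitz on each simplex, Fubini's theorem on
the polytopes gives the coarea inequality
\begin{equation}\label{eq:coarea}
  \int_{\IR} \theta(s) \cdot \vol_{p-1}\bigl(B \cap \{\varphi_x = s\}\bigr) \, ds
  \le \int_B \theta \circ \varphi_x \, d\vol_p
\end{equation}
for every polyhedron $B$ of dimension $\le p$, $p \ge 1$, and every Borel function
$\theta \ge 0$.

\subsection{Removing one piece}

Fix an integer $N \ge 1$ with $2^{-N}(2D)^{2\ell+2} \le 1/4$, and put
$\rho = \ell + 1 + N$. The point of the next lemma is that a single choice of $A$
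works for all weights $\psi_x$ at once.

\begin{lemma}\label{lem:piece}
Let $v \in X$, $V > 0$ and $1 \le p \le n$. Let $W$ be a polyhedron of dimension
$\le p$ with $\vol_p(W \cap B_v(\rho)) \le (2D)^\rho V$. Then there is a
polyhedron $A \subseteq W \cap B_v(\rho)$ such that
\begin{enumerate}
\item\label{lem:piece:core} $\cl(W \setminus A)$ does not meet $B_v(\ell)$;
\item\label{lem:piece:estimate} for every $x \in X$ we have
\[
  \int_{\partial_W A} \psi_x \, d\vol_{p-1} \le
  (6D - 1) \int_A \psi_x \, d\vol_p + \frac{V}{2} \cdot (2D)^{-\delta(x,v)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\gamma = \log(2D)$ and $\eta = (2D)^{-\rho}V/8$. On the set of polyhedra
$E \subseteq W \cap B_v(\rho)$ consider the functional
\[
  I(E) = \vol_{p-1}(\partial_W E) - 4D \cdot \vol_p(E).
\]
It is finite and bounded below. Choose $E$ with $I(E) \le \inf I + \eta$, and put
$W' = \cl(W \setminus E)$. We compare $E$ first with smaller and then with larger
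sets.

Let $x \in X$ with $\delta(x,v) < \infty$ and $s \in \IR$. The frontier of
$E \cap \{\varphi_x \ge s\}$ in $W$ is contained in the union of
$\partial_W E \cap \{\varphi_x \ge s\}$ and $E \cap \{\varphi_x = s\}$. By the
choice of $E$,
\[
  \vol_{p-1}\bigl(\partial_W E \cap \{\varphi_x < s\}\bigr) \le
  \vol_{p-1}\bigl(E \cap \{\varphi_x = s\}\bigr)
  + 4D \cdot \vol_p\bigl(E \cap \{\varphi_x < s\}\bigr) + \eta.
\]
On $B_v(\rho)$ we have $\varphi_x \ge \delta(x,v) - \rho$ by~\eqref{eq:basic}.
Multiply the inequality by $\gamma e^{-\gamma s}$ and integrate over
$s \ge \delta(x,v) - \rho$. Using
$\psi_x = \int_{\varphi_x}^\infty \gamma e^{-\gamma s} ds$ and~\eqref{eq:coarea},
we obtain
\begin{equation}\label{eq:inner}
  \int_{\partial_W E} \psi_x \, d\vol_{p-1} \le
  (\gamma + 4D) \int_E \psi_x \, d\vol_p + \frac{V}{8} \cdot (2D)^{-\delta(x,v)}.
\end{equation}
Note that $\gamma + 4D \le 6D - 1$.

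For $s \le \rho$ put $b(s) = \vol_p(W' \cap B_v(s))$ and
$E_s = E \cup (W \cap B_v(s))$. Then $\vol_p(E_s) = \vol_p(E) + b(s)$, because
$E \cap W'$ has dimension $\le p-1$. Moreover
\begin{equation}\label{eq:frontier}
  \partial_W E_s \subseteq \partial_W E \cup \bigl(W' \cap \{\varphi_v = s\}\bigr).
\end{equation}
The choice of $E$ therefore gives
$4D \cdot b(s) \le \vol_{p-1}(W' \cap \{\varphi_v = s\}) + \eta$. Integrate this
over an interval of length one and use~\eqref{eq:coarea} and the monotonicity of
$b$. This yields $4D \cdot b(s) \le b(s+1) + \eta$ for $s + 1 \le \rho$. After $N$
iterations,
\[
  b(\ell + 1) \le (4D)^{-N} b(\rho) + \eta \le 2^{-N} (2D)^{\ell+1} V + \eta.
\]
By~\eqref{eq:coarea} there is $r \in (\ell, \ell+1)$ with
$\vol_{p-1}(W' \cap \{\varphi_v = r\}) \le b(\ell+1)$. On this level set
$\psi_x \le (2D)^{\ell + 1 - \delta(x,v)}$. So the integral of $\psi_x$ over it is
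at most
\[
  \bigl(2^{-N}(2D)^{2\ell+2} V + \eta (2D)^{\ell+1}\bigr) (2D)^{-\delta(x,v)}
  \le \frac{3V}{8} \cdot (2D)^{-\delta(x,v)}.
\]
Put $A = E_r$. Assertion~\ref{lem:piece:core} holds since $r > \ell$.
Assertion~\ref{lem:piece:estimate} follows from the last estimate,
\eqref{eq:inner} and~\eqref{eq:frontier}.
\end{proof}

\subsection{The filtration associated to a coloring}

Put $L = 2(\rho + \ell + 1)$. Choose $m$, the space $\Omega$ of $L$-colorings with
$m$ colors, and an invariant measure $\mu$ as in Lemma~\ref{lem:measure}.

\begin{proposition}\label{pro:filtration}
To every $\omega \in \Omega$ one can assign polyhedra
\[
  |Y| = Z_0 \supseteq Z_1 \supseteq \cdots \supseteq Z_n = \emptyset
\]
and polyhedra $A_{j,v} \subseteq B_v(\rho)$, for $0 \le j < n$ and $v \in X$, such
that:
\begin{enumerate}
\item\label{pro:filtration:cover} $Z_j = \bigcup_v A_{j,v}$, and
  $A_{j,v} \cap A_{j,v'} \subseteq Z_{j+1}$ for $v \ne v'$;
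\item\label{pro:filtration:equivariant} $Z_j(g\omega) = gZ_j(\omega)$ and
  $A_{j,gv}(g\omega) = gA_{j,v}(\omega)$ for $g \in G$;
\item\label{pro:filtration:local} the intersections of these sets with a given
  compact subset of $|Y|$ depend only on the restriction of $\omega$ to some
  finite subset of $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
We construct the $Z_j$ inductively so that $Z_j$ has dimension $\le n-j$ and
\begin{equation}\label{eq:induction}
  \int_{Z_j} \psi_x \, d\vol_{n-j} \le V_j \qquad \text{for all } x \in X.
\end{equation}
For $j = 0$ this is Lemma~\ref{lem:volume}. Suppose that $Z_j$ is given for some
$j < n$, and put $p = n - j$.

We first fix a rule for applying Lemma~\ref{lem:piece}. Consider all triples
$(v,\kappa,W)$, where $v \in X$, the map $\kappa$ is an injection from the ball of
radius $\rho + \ell + 1$ around $v$ to $\{1, \ldots, m\}$, and
$W \subseteq B_v(\rho+1)$ is a polyhedron satisfying the hypothesis of
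Lemma~\ref{lem:piece} with $V = V_j$. An element of $G$ which fixes such a triple
fixes the ball pointwise, since $\kappa$ is injective. Hence it fixes
$B_v(\rho+1)$ pointwise. So we can choose a polyhedron $A$ as in the lemma for one
triple in each $G$-orbit and extend by translation. This gives an equivariant rule
$(v,\kappa,W) \mapsto A(v,\kappa,W)$.

Now let $\omega \in \Omega$. Put $W_0 = Z_j$. For $c = 1, \ldots, m$ in turn, and
for all $v$ with $\omega(v) = c$ at once, put
\[
  A_{j,v} = A\bigl(v, \kappa_v, W_{c-1} \cap B_v(\rho+1)\bigr),
  \qquad
  W_c = \cl\Bigl(W_{c-1} \setminus \bigcup_{\omega(v) = c} A_{j,v}\Bigr),
\]
where $\kappa_v$ is the restriction of $\omega$ to the ball around $v$. It is
injective by the choice of $L$. The volume hypothesis follows
from~\eqref{eq:induction} for $x = v$, since $W_{c-1} \subseteq Z_j$.

For vertices $v$ of the same color the sets $B_v(\rho+1)$ are pairwise disjoint
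by~\eqref{eq:basic}. Also $A_{j,v}$ lies in the interior of $B_v(\rho+1)$. Hence
$F_v := A_{j,v} \cap W_{\omega(v)}$ is the frontier of $A_{j,v}$ that appears in
Lemma~\ref{lem:piece}, and $W_{\omega(v)}$ does not meet $B_v(\ell)$. As the sets
$B_v(\ell)$ cover $|Y|$, we get $W_m = \emptyset$ and thus
$Z_j = \bigcup_v A_{j,v}$. Put
\[
  Z_{j+1} = \bigcup_{v \in X} F_v.
\]
The union is locally finite, so this is a polyhedron of dimension $\le p-1$. Let
$v \ne v'$. If the colors agree, $A_{j,v}$ and $A_{j,v'}$ are disjoint. If
$\omega(v) < \omega(v')$, then $A_{j,v'} \subseteq W_{\omega(v)}$, so their
intersection lies in $F_v$. This proves~\ref{pro:filtration:cover}. In particular
the overlaps are null sets for $\vol_p$. Summing
Lemma~\ref{lem:piece}~\ref{lem:piece:estimate} over $v$ and
using~\eqref{eq:basic} gives
\[
  \int_{Z_{j+1}} \psi_x \, d\vol_{p-1} \le
  (6D-1) \int_{Z_j} \psi_x \, d\vol_p + V_j \le V_{j+1}.
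\]
This completes the induction step.

Assertion~\ref{pro:filtration:equivariant} holds because the rules are
equivariant. Assertion~\ref{pro:filtration:local} holds because there are $nm$
rounds in total, and in each round the choice at $v$ uses only data within a
bounded distance of $v$.

Finally, suppose that $Z_n$ contains a point of an $n$-simplex with first vertex
$x$. At this point $\psi_x \ge (2D)^{-\ell}$. Since $\vol_0$ counts points,
\eqref{eq:induction} gives $V_n \ge (2D)^{-\ell}$. This contradicts
Lemma~\ref{lem:volume}. So $Z_n$ is empty.
\end{proof}

\subsection{Proof of Theorem~\ref{the:vanishing}}

The second barycentric subdivision of $|Y|$ is a locally finite simplicial complex
with a simplicial $G$-action. Let $\dist$ be its $\ell^1$-metric. It is
$G$-invariant, and the $1$-neighborhood of a compact set lies in a finite
subcomplex. We put $\dist(y,\emptyset) = \infty$.

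Let $\omega \in \Omega$. By
Proposition~\ref{pro:filtration}~\ref{pro:filtration:cover}, the sets
$U_{j,v} = A_{j,v} \setminus Z_{j+1}$ for fixed $j$ are pairwise disjoint and
cover $Z_j \setminus Z_{j+1}$. Each is open in $Z_j$, since its complement is the
locally finite union of $Z_{j+1}$ and the other $A_{j,v'}$. Define continuous
functions on $|Y|$ by
\[
  u_{j,v}(y) = \max\Bigl\{0, \;
  \min\bigl\{1, \dist(y, Z_j \setminus U_{j,v})\bigr\} - \dist(y,U_{j,v})\Bigr\}.
\]
Then $u_{j,v}$ is positive on $U_{j,v}$. If $u_{j,v}(y) > 0$, then
$\dist(y,U_{j,v}) < \dist(y,U_{j,v'})$ for all $v' \ne v$. So for fixed $j$ at
most one of the numbers $u_{j,v}(y)$ is non-zero. Only finitely many of the
functions are non-zero on a given simplex. Their sum is positive everywhere,
because $Z_n = \emptyset$.

Let $J$ be the join of $n$ copies of $X$, indexed by $j = 0, \ldots, n-1$. It is a
simplicial complex of dimension $n-1$. Dividing the $u_{j,v}$ by their sum gives
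the barycentric coordinates of a continuous map
\[
  \alpha_\omega \colon |Y| \to J.
\]
By Proposition~\ref{pro:filtration} we have
$\alpha_{g\omega}(gy) = g\alpha_\omega(y)$, and the restriction of $\alpha_\omega$
to a given simplex depends only on finitely many values of $\omega$.

Let $S_*(J)$ be the singular chain complex of $J$ over $k$. It consists of smooth
modules, since a singular simplex lies in a finite subcomplex. For a simplex
$\sigma$ of $Y$, of any dimension and with characteristic map $\chi_\sigma$, put
\[
  \Phi(\sigma) = \sum_{\tau}
  \mu\bigl(\{\omega \in \Omega \mid \alpha_\omega \circ \chi_\sigma = \tau\}\bigr)
  \cdot \tau,
\]
where $\tau$ runs through the singular simplices of $J$. The sum is finite and the
sets are clopen. Additivity and invariance of $\mu$ show that
$\Phi \colon C_*(Y) \to S_*(J)$ is a $G$-chain map. It respects the augmentations
to $k$ because $\mu(\Omega) = 1$.

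Order the vertices of each simplex of $J$ by the index $j$. This gives a
$G$-equivariant homology equivalence from the simplicial chain complex
$C_*^{\mathrm{simp}}(J)$ to $S_*(J)$, and also a $G$-chain map
$C_*^{\mathrm{simp}}(J) \to C_*(X)$ which forgets the indices. As $C_*(Y)$ is a
bounded complex of projective modules, $\Phi$ lifts up to $G$-chain homotopy to
$C_*^{\mathrm{simp}}(J)$. The composite
\[
  C_*(Y) \to C_*^{\mathrm{simp}}(J) \to C_*(X)
\]
respects the augmentations. It is zero in degree $n$, since $\dim J = n-1$.
Because $C_*(X)$ is a resolution of $k$, any two $G$-chain maps
$C_*(Y) \to C_*(X)$ respecting the augmentations are $G$-chain homotopic.
Theorem~\ref{the:vanishing} follows. \qed

\section{Finite projective dimension}\label{sec:syzygy}

\subsection{The criterion for weighted chain complexes}

\begin{proposition}\label{pro:criterion}
Let $X$ be a $G$-graph of degree at most $D$ and let $n \ge (2D)^{8\lambda+8}$.
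Let $M$ be an $R[G]$-module which is projective over $R$, and let $P_*$ be a
projective resolution of $M$. Suppose that there are a weighted chain complex
$F_*$ of slope $\lambda$ with an augmentation to $M$, and a $G$-chain map from the
$n$-skeleton of $P_*$ to $F_*$ respecting the augmentations. Then $\pd M < n$.
\end{proposition}

\begin{proof}
Let $Y$ be as in Section~\ref{sec:vanishing}. By Lemma~\ref{lem:comparison} we get
a $G$-chain map $f_*$ from the $n$-skeleton of $P_*$ to $C_*(X) \otimes_k M$ which
respects the augmentations and takes values in $C_*(Y) \otimes_k M$. By
Theorem~\ref{the:vanishing} there are $G$-maps $h_j \colon C_j(Y) \to C_{j+1}(X)$
such that the inclusion in degree $n$ is $\partial h_n + h_{n-1}\partial$. Hence
\begin{equation}\label{eq:homotopy}
  f_n = (\partial h_n \otimes 1) \circ f_n
  + (h_{n-1} \otimes 1) \circ f_{n-1} \circ d.
\end{equation}

Since $C_*(X) \otimes_k M$ is a projective resolution of $M$, there is a $G$-chain
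map $g_* \colon C_*(X) \otimes_k M \to P_*$ over $\id_M$. On the $n$-skeleton of
$P_*$, the composite $g_*f_*$ is homotopic to the inclusion into $P_*$. So
$\id - g_nf_n = ds_n + s_{n-1}d$ holds on $P_n$ for suitable $G$-maps $s_j$.

Let $z \colon P_n \to M'$ be a cocycle with values in any $R[G]$-module $M'$. Then
$zds_n = 0$ and $zg_n(\partial \otimes 1) = zdg_{n+1} = 0$.
With~\eqref{eq:homotopy} we obtain
\[
  z = \bigl(zg_n(h_{n-1} \otimes 1)f_{n-1} + zs_{n-1}\bigr) \circ d.
\]
Thus $\Ext^n(M,M') = 0$ for all $M'$.
\end{proof}

\subsection{Proof of Theorem~\ref{the:syzygy} and Corollary~\ref{cor:perfect}}

\begin{proof}[Proof of Theorem~\ref{the:syzygy}]
\ref{the:syzygy:n} Let $X = G/K$, and join distinct vertices $gK$ and $g'K$ if
$g^{-1}g' \in S$. This is a $G$-graph of degree at most $D$. The given resolution
$P_*$ is projective by Lemma~\ref{lem:projective}. Let $F_*$ be its $n$-skeleton,
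with $F_j(gK,j) = gW_j$ and all other summands zero. This is a weighted chain
complex of slope $1$. Apply Proposition~\ref{pro:criterion}.

\ref{the:syzygy:all} The cokernel of $d_{l+1}$ is an $l$-th syzygy of $M$ and
therefore projective over $R$. Apply~\ref{the:syzygy:n} to its resolution by the
modules $\ind_K^G W_i$, $i \ge l$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:perfect}]
Every compact set is contained in a set $S$ as in Theorem~\ref{the:syzygy}. So a
module with a resolution of the stated kind has finite projective dimension, and a
sufficiently high syzygy in this resolution is finitely generated projective.

Conversely, consider a finite resolution by finitely generated projective modules.
Choose $K$ such that all its terms are direct summands of modules $R[G/K]^r$. By
adding elementary complexes we can arrange that all terms but the last have the
form $R[G/K]^{r_i}$, and that the last is the image of an idempotent endomorphism
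$\pi$ of some $R[G/K]^r$. Replace it by $R[G/K]^r$ and continue the resolution
with $1 - \pi, \pi, 1 - \pi, \ldots$. Only finitely many different differentials
occur.
\end{proof}

\subsection{Proof of Theorem~\ref{the:periodic} and Corollary~\ref{cor:Talelli}}

\begin{proof}[Proof of Theorem~\ref{the:periodic}]
Splicing gives a periodic projective resolution $P_*$ of $M$ in which $M$ occurs
as an arbitrarily high syzygy. In particular $M$ is projective over $R$. Choose
$K$ and $r$ such that $P_0, \ldots, P_{q-1}$ are direct summands of $R[G/K]^r$.
Extend the differentials and the augmentation by zero on complementary summands.
This gives a periodic augmented chain complex $F_*$ with $F_j = R[G/K]^r$, which
contains $P_*$ as a subcomplex. Its differentials are supported in one compact
set. As in the proof of Theorem~\ref{the:syzygy}, it is a weighted chain complex
of slope $1$ for a suitable graph structure on $G/K$.
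Proposition~\ref{pro:criterion} shows $\pd M < \infty$. Since $M$ is an
arbitrarily high syzygy of itself, it is projective.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Talelli}]
Take $k = R = \IZ$ and a resolution $P_*$ of $\IZ$ by finitely generated free
$\IZ[G]$-modules, with syzygies $M_i$. For large $i$ the functors $\Ext^1(M_i,-)$
and $\Ext^1(M_{i+q},-)$ are naturally equivalent. By a theorem of Hilton and
Rees~\cite{HR}, such an equivalence is induced by a map $M_i \to M_{i+q}$ which is
invertible modulo maps factoring through projectives.

Add a finitely generated free module $Q$ to the source to make this map
surjective. It then splits, because a map factoring through a projective lifts
along a surjection. Its kernel $Q'$ is a direct summand whose identity factors
through a projective, so $Q'$ is finitely generated projective. Thus
$M := M_i \oplus Q \cong M_{i+q} \oplus Q'$. Adding $Q'$ at the left end and $Q$
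at the right end of
\[
  0 \to M_{i+q} \to P_{i+q-1} \to \cdots \to P_i \to M_i \to 0
\]
gives an exact sequence as in Theorem~\ref{the:periodic}. Hence $M$, and with it
$M_i$, is projective.
\end{proof}

\section{Actions on complexes with finitely generated homology}\label{sec:actions}

Let $Z$ be as in Theorem~\ref{the:actions}, of dimension $z$. Let $X$ be the
$G$-set of its cells and $C_*$ its cellular chain complex over $k$. Let
$J_* \subseteq C_*$ be the kernel of the augmentation $C_* \to k$. It is a bounded
complex of free $k$-modules with finitely generated homology. In this section
$R = k$ until the last subsection. We will build a resolution of $k$ from copies
of $C_*$ and show that it can be weighted.

\subsection{The tensor product with $J_*$}

We use the homological perturbation lemma in the form given in~\cite{Crainic}. Let
$i \colon (B',b') \to (B,b)$ and $p \colon (B,b) \to (B',b')$ be homology
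equivalences of chain complexes with $ip = 1 + bh + hb$. Let $\beta$ be an
endomorphism of $B$ of degree $-1$ such that $(b + \beta)^2 = 0$ and $1 - \beta h$
is invertible. Put $\Theta = (1 - \beta h)^{-1}\beta$. Then $b' + p\Theta i$ is a
differential, and
\[
  i + h\Theta i \colon (B', b' + p\Theta i) \to (B, b + \beta)
\]
is a homology equivalence.

For each $x \in X$, the complex $J_*$ is $G_x$-chain homotopy equivalent to a
bounded complex $E_x$ in non-negative degrees whose terms are smooth
$k[G_x]$-modules, free of finite rank over $k$. If $k = \IQ$, we can take the
homology of $J_*$, since smooth $\IQ[G_x]$-modules are semisimple. If $G$ is
discrete, then $J_*$ consists of projective $k[G_x]$-modules by
Lemma~\ref{lem:projective}, and the ring $k[G_x]$ is Noetherian of global
dimension at most one. Choose $E_x$, homotopy inverse maps
$i_x \colon E_x \to J_*$ and $p_x \colon J_* \to E_x$, and a homotopy $h_x$ for
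one $x$ in each orbit, and extend these choices equivariantly.

Call a chain complex $P_*$ of $k[G]$-modules in non-negative degrees
\emph{$X$-graded} if it comes with decompositions $P_j = \bigoplus_x P_j(x)$ into
free $k$-modules of finite rank such that $gP_j(x) = P_j(gx)$. Then each $P_j$ is
finitely generated, and it is projective by Lemma~\ref{lem:projective}. The
complex $C_*$ is $X$-graded.

Given an $X$-graded complex $P_*$, apply the perturbation lemma to
\[
  B = P_* \otimes_k J_* = \bigoplus_x P_*(x) \otimes_k J_*
  \qquad \text{and} \qquad
  B' = \bigoplus_x P_*(x) \otimes_k E_x.
\]
Here $b$, $b'$, $i$, $p$ and $h$ act on the second factors only, with the usual
signs, and $\beta = d_P \otimes 1$. Since $\beta h$ lowers the degree in $P_*$, it
is locally nilpotent, and $\Theta = \beta + \beta h \beta + \cdots$. We obtain an
$X$-graded complex $T(P_*)$, with underlying module $B'$, and a $G$-equivariant
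homology equivalence
\[
  T(P_*) \to P_* \otimes_k J_*.
\]
In degrees $\le j$, both depend only on the $j$-skeleton of $P_*$.

\subsection{A weighted resolution of the trivial module}

\begin{lemma}\label{lem:resolution}
There are a $G$-graph structure on $X$ and an $X$-graded resolution $P_*$ of $k$
which is a weighted chain complex of slope $z + 1$.
\end{lemma}

\begin{proof}
For an $X$-graded complex $P_*$ with an augmentation $\epsilon \colon P_* \to k$,
let $a$ be the composite
\[
  T(P_*) \to P_* \otimes_k J_* \xrightarrow{\epsilon \otimes 1} J_* \subseteq C_*.
\]
The mapping cone of $a$ is $C_j \oplus T(P_*)_{j-1}$ in degree $j$. It is
$X$-graded and inherits an augmentation from $C_*$. Its $j$-skeleton depends only
on the augmented $(j-1)$-skeleton of $P_*$. By recursion on the degree, starting
with $P_0 = C_0$, we can therefore construct an augmented $X$-graded complex $P_*$
which is equal to the mapping cone of its own map $a$.

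We show that $P_*$ is a resolution. Its augmentation is surjective. The kernel
$\widetilde P_*$ is the mapping cone of $T(P_*) \to J_*$. The map
$\epsilon \otimes 1$ is surjective with kernel $\widetilde P_* \otimes_k J_*$.
Hence
\[
  H_j(\widetilde P_*) \cong H_{j-1}(\widetilde P_* \otimes_k J_*).
\]
If $H_j(\widetilde P_*) = 0$ for $j < s$, then the same holds for
$\widetilde P_* \otimes_k J_*$, because $J_*$ is a complex of free $k$-modules in
non-negative degrees. So $H_j(\widetilde P_*) = 0$ for $j < s+1$. By induction
$\widetilde P_*$ is acyclic.

Next we choose the graph. Join distinct $x, y \in X$ if the differential of $C_*$
or the map $a$ has a non-zero component between the summands indexed by $x$ and
$y$, in either direction. The map $a$ vanishes in degrees above $z$, and in each
degree its source is finitely generated. So there are only finitely many
$G$-orbits of edges. Since the isotropy groups are compact and open, the graph has
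bounded degree.

Finally we define the weights, again by recursion on the degree. The summand
$C_j \subseteq P_j$ has weight $j$. If $P_i(x,w)$ has been defined, we give the
corresponding summand $P_i(x,w) \otimes_k E_x$ of the mapping cone the weight
$w + z + 1$. It lies in degrees $\ge i+1$. By induction, the weights in degree $j$
are at most $(z+1)j$.

The differential of $P_*$ has three kinds of components. Those within $C_*$ lower
the weight by one and move the vertex by at most one. Those given by $a$ go from
weight at least $z+1$ to weight at most $z$, and also move the vertex by at most
one. Those within $T(P_*)$ are sums of composites of two types of maps: components
of the differential of $P_*$ in lower degrees, and maps acting only on the second
tensor factor. The former satisfy the condition of Definition~\ref{def:weighted}
by induction. The latter change neither the vertex nor the weight. By the triangle
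inequality the composites satisfy the condition as well.
\end{proof}

\subsection{Proof of Theorem~\ref{the:actions} and Corollary~\ref{cor:complexes}}

\begin{proof}[Proof of Theorem~\ref{the:actions}]
Apply Proposition~\ref{pro:criterion} with $M = k$ and $F_* = P_*$ the resolution
of Lemma~\ref{lem:resolution}. We get $\pd k < \infty$. As all $P_j$ are finitely
generated, truncating $P_*$ gives a finite resolution $Q_*$ of $k$ by finitely
generated projective modules.

Now let $R$ be any $k$-algebra and $M$ an $R[G]$-module which is projective over
$R$. Each $Q_j \otimes_k M$ is a direct summand of a sum of modules $\ind_U^G M$,
and so is projective by Lemma~\ref{lem:projective}. Since $Q_* \to k$ splits over
$k$, the complex $Q_* \otimes_k M$ is a projective resolution of $M$. If $R$ has
global dimension $l$, this applies to the $l$-th syzygy of any $R[G]$-module. So
the global dimension is at most $l$ plus the length of $Q_*$.
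\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:complexes}]
Apply Theorem~\ref{the:actions} to $G = \pi$ and $Z = \widetilde B$. Taking
$k = \IQ$ gives the first assertion. For the second take $k = \IZ$. Then $\pi$ is
finitely presented and of type $\FP$, which means that $K(\pi,1)$ is finitely
dominated, see~\cite[Chapter~VIII]{Brown}.

In the third assertion $\widetilde B$ is simply connected with finitely generated
homology, hence homotopy equivalent to a finite complex. So
$\widetilde B \to B \to K(\pi,1)$ is a fibration sequence of connected finitely
dominated spaces. In such a sequence the total space is a Poincar\'e space if and
only if the fiber and the base are, see~\cite{Klein}.
\end{proof}

\end{document}
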